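\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{questions}[theorem]{Questions}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title[Eigenbases with few nodal domains]{Eigenbases of the sphere with the least possible number of nodal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Spherical harmonic, Nodal domain, Orthonormal basis.}
\subjclass[2020]{58J50, 35P05, 33C55.}

\begin{abstract}
By theorems of Stern and Lewy, the least number of nodal domains of a spherical harmonic of degree $\ell\ge1$ is two when $\ell$ is odd, and three when $\ell$ is even. We first prove that every eigenspace of $\mathbb{S}^2$ has an \emph{orthonormal basis} whose elements all attain this minimum. The sphere therefore has a complete eigenbasis in which no function has more than three nodal domains, and the projective plane has one in which every nonconstant function has exactly two. This gives a negative answer, for closed surfaces, to the question whether the number of nodal domains must be unbounded along an eigenbasis. Counterexamples were previously known in dimension three. We then show that arbitrary orthonormal bases of finitely many eigenspaces can be selected simultaneously by a small conformal change of the metric. Hence, for every $n$, there are real analytic metrics arbitrarily close to the round one whose first $n$ eigenvalues are simple, with eigenfunctions having at most three nodal domains.
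\end{abstract}

\maketitle

\section{Introduction}\label{S-int}

Let $(M,g)$ be a closed connected Riemannian surface, with Laplace--Beltrami operator $\Delta$. By an \emph{eigenbasis} we mean an orthonormal basis $(u_k)_{k\ge1}$ of $L^2(M)$, made of real functions such that
\begin{equation*}
-\Delta u_k=\lambda_k u_k,\qquad 0=\lambda_1<\lambda_2\le\lambda_3\le\cdots
\end{equation*}
The connected components of $\{u\ne0\}$ are the \emph{nodal domains} of a function $u$, and we write $\nu(u)$ for their number. Courant's theorem gives the upper bound $\nu(u_k)\le k$.

For individual eigenfunctions, there is no lower bound tending to infinity. Let $\cH_\ell$ be the space of real spherical harmonics of degree $\ell$ on the round sphere $(\Ss^2,g_0)$. It has dimension $2\ell+1$.

\begin{theorem}[Stern \cite{St}, Lewy \cite{Le}; see also \cite{BH}]\label{T-SL}
For $\ell\ge1$, the minimum of $\nu$ on $\cH_\ell\setminus\{0\}$ is
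\begin{equation*}
\nu_\ell=2 \ \text{ if $\ell$ is odd},\qquad \nu_\ell=3 \ \text{ if $\ell$ is even}.
\end{equation*}
\end{theorem}

We call $f\in\cH_\ell\setminus\{0\}$ \emph{minimal} if $\nu(f)=\nu_\ell$. Minimal harmonics are very rare. Nazarov and Sodin \cite{NS} proved that the number of nodal domains of a random element of $\cH_\ell$ is of order $\ell^2$, outside an event of exponentially small probability. One could thus expect that eigenfunctions with few nodal domains never make up a whole eigenbasis.

\begin{questions}\label{Q}
Let $M$ be a closed connected surface.
\begin{enumerate}
\item Does $\limsup_{k\to\infty}\nu(u_k)=+\infty$ hold for every metric on $M$ and every eigenbasis?
\item Given an integer $b$, is there an integer $n$ such that, for every metric on $M$, some eigenfunction associated with one of $\lambda_1,\dots,\lambda_n$ has at least $b$ nodal domains?
\end{enumerate}
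\end{questions}

The unboundedness of the nodal count is listed as an open problem by Bonnaillie-No\"el, Helffer and Hoffmann-Ostenhof \cite[Section~6.1]{BHH}, and by Zelditch \cite[Section~5]{Ze}. When there are multiple eigenvalues, the problem has two readings, according to whether the eigenbasis is given or may be chosen. Question~\ref{Q}(1) is the first reading, and Question~\ref{Q}(2) is a uniform version of the second. We do not settle the second reading for a fixed metric, see Section~\ref{S-fin}.

In dimension two, the results we know of point to a positive answer. Ghosh, Reznikov and Sarnak \cite{GRS} obtained growing lower bounds for Maass forms, under the Lindel\"of hypothesis. Jung and Zelditch \cite{JZ1} proved that $\nu(u_k)$ tends to infinity along a subsequence of density one, for bases of even and odd eigenfunctions on certain negatively curved surfaces with an isometric involution. The closest result in the opposite direction is also theirs, and is three-dimensional. In \cite{JZ2}, they construct an eigenbasis of the flat torus $\mathbb{T}^3$ whose nonconstant elements all have two nodal domains. In dimension three, the positive and the negative sets can pass around each other. On a surface, joining two positive regions across a nodal crossing separates the two negative ones there, so the crossings have to be opened in a globally coherent way.

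\medskip
We answer both questions negatively, on $\Ss^2$ and on $\RP^2$. In the first part of the paper, Sections~\ref{S-pre} to~\ref{S-bas}, we prove that, for every $\ell\ge1$, the space $\cH_\ell$ has an orthonormal basis of minimal harmonics, see Theorem~\ref{T-basis}. Section~\ref{S-pre} collects the tools. The usual basis of $\cH_\ell$ cannot simply be perturbed, because all harmonics near the zonal one have $\ell+1$ nodal domains. In Section~\ref{S-low}, we replace its first five elements by five rotated copies of one explicit minimal harmonic. In Section~\ref{S-high}, we show that each remaining element becomes minimal after an arbitrarily small perturbation by the preceding ones. This triangular structure allows us to keep orthogonality in Section~\ref{S-bas}.

In the second part, Section~\ref{S-met}, we remove the multiplicities. We prove that any orthonormal bases of $\cH_1,\dots,\cH_N$ are limits of eigenfunctions associated with simple eigenvalues of nearby conformal metrics, see Proposition~\ref{P-met}. This yields metrics on $\Ss^2$ whose first $n$ eigenfunctions have at most three nodal domains, for any given $n$, see Theorem~\ref{T-met}. Section~\ref{S-fin} discusses what remains open.

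\section{Preliminaries}\label{S-pre}

In Sections~\ref{S-pre} to \ref{S-bas}, the degree $\ell\ge1$ is fixed, and $L=\ell(\ell+1)$.

\subsection{Nodal domains under perturbation}

The three lemmas below are classical in substance, compare \cite{Le,BH}.

\begin{lemma}\label{L-core}
Let $f\in\cH_\ell\setminus\{0\}$. In each nodal domain $U$ of $f$, there is a compact connected set $K_U$, with the following property. If $-\Delta u=\rho u$, with $\rho$ smooth and $0\le\rho\le2L$, and if $\|u-f\|_\infty$ is small enough, then every nodal domain of $u$ contains one of the sets $K_U$. In particular, $\nu(u)\le\nu(f)$, and the minimal harmonics form an open subset of $\cH_\ell$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a nodal domain of $u$, and $\psi=u\,\mathbf 1_\Omega$. Then $\psi\in H^1(\Ss^2)$, and $\|\nabla\psi\|_2^2\le2L\|\psi\|_2^2$. The H\"older and Sobolev inequalities give
\[
\|\psi\|_2^2\le|\Omega|^{1/2}\|\psi\|_4^2\le C(2L+1)\,|\Omega|^{1/2}\|\psi\|_2^2 ,
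\]
so that $|\Omega|\ge\delta$, for some $\delta>0$ depending only on $L$. Since $\{f=0\}$ has measure zero, we can choose the sets $K_U$ so that the complement of their union has area less than $\delta$. Then $\Omega$ meets some $K_U$. If $u$ is close to $f$, it does not vanish on the connected set $K_U$, and hence $K_U\subset\Omega$.
\end{proof}

Let $U,U'$ be nodal domains on which $f$ has the same sign $\sigma$, and let $g\in\cH_\ell$. We say that $g$ \emph{links} $U$ and $U'$ if some path from $U$ to $U'$ stays in $U\cup U'$ except at one point $z$, and $\sigma g(z)>0$. For instance, if two nodal lines of $f$ cross at $z$ and $g(z)\ne0$, then $g$ links the two opposite sectors in which $f$ has the sign of $g(z)$.

\begin{lemma}\label{L-link}
Let $f_\varepsilon=f+\varepsilon g+O(\varepsilon^2)$ in $\cH_\ell$. If $g$ links $U$ and $U'$ then, for small $\varepsilon>0$, the sets $K_U$ and $K_{U'}$ lie in the same nodal domain of $f_\varepsilon$.
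\end{lemma}

\begin{proof}
Extend the path so that it runs from $K_U$ to $K_{U'}$. On the part of the path near $z$, we have $\sigma f\ge0$ and $\sigma g\ge c>0$. On the rest, $\sigma f\ge c'>0$. Hence $\sigma f_\varepsilon>0$ on the whole path.
\end{proof}

\begin{lemma}\label{L-even}
Let $u$ be a continuous even function on $\Ss^2$ which takes both signs. Then $\nu(u)\ge3$. If $\nu(u)=3$, the induced function on $\RP^2$ has exactly two nodal domains.
\end{lemma}

\begin{proof}
If a nodal domain is invariant under the antipodal map, its image in $\RP^2$ contains a noncontractible loop. Two such loops always meet. Hence a positive and a negative nodal domain cannot both be invariant, which excludes $\nu(u)=2$. If $\nu(u)=3$, the domain which is alone of its sign is invariant, and the other two must be exchanged.
\end{proof}

\subsection{Legendre functions}

We use the spherical coordinates
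\[
(x,y,z)=(\sin\theta\cos\phi,\ \sin\theta\sin\phi,\ \cos\theta).
\]
Let $P=P_\ell$ be the Legendre polynomial, with $P(1)=1$, and let $P^k(\theta)=\sin^k\theta\,P^{(k)}(\cos\theta)$. We have the orthogonal decomposition
\[
\cH_\ell=\cE_0\oplus\dots\oplus\cE_\ell,\qquad
\cE_k=\operatorname{span}\{P^k(\theta)\cos k\phi,\ P^k(\theta)\sin k\phi\}.
\]
The elements of $\cE_k$ are the harmonics of \emph{order} $k$. We write $\cE_{<m}=\cE_0\oplus\dots\oplus\cE_{m-1}$. Recall the classical formulas
\begin{gather}
\int_0^\pi (P^k)^2\sin\theta\,d\theta=\frac{(\ell+k)!}{(\ell-k)!}\int_0^\pi (P^0)^2\sin\theta\,d\theta,\label{E-norm}\\
P^{k+1}=2k\cot\theta\,P^k-(\ell+k)(\ell-k+1)P^{k-1}.\label{E-rec0}
\end{gather}
Dividing $P^k$ by $P^{(k)}(1)=\frac{(\ell+k)!}{2^k\,k!\,(\ell-k)!}$, we obtain
\begin{equation}\label{E-Q}
Q_k(\theta):=\frac{P^k(\theta)}{P^{(k)}(1)}=\sin^\ell\theta\;p_k(\cot\theta),
\end{equation}
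where $p_k$ is a monic polynomial of degree $\ell-k$, even or odd. With $p_{\ell+1}=0$, relation \eqref{E-rec0} becomes
\begin{equation}\label{E-rec}
t\,p_k=p_{k-1}+b_k\,p_{k+1},\qquad b_k=\frac{L-k(k+1)}{4k(k+1)},\qquad 1\le k\le\ell .
\end{equation}
Since $b_k>0$ for $k<\ell$, the zeros of $p_k$ are real and simple, and they strictly interlace those of $p_{k-1}$. By \eqref{E-rec}, the sum of the squares of the positive zeros of $p_1$ is $\sum_{k=2}^{\ell}b_k<L/8$. Therefore,
\begin{equation}\label{E-zero}
P'(\cos\theta)=0\quad\Longrightarrow\quad|\cot\theta|<\sqrt{L/8}.
\end{equation}

\section{Harmonics of order at most two}\label{S-low}

\begin{proposition}\label{P-low}
For $\ell\ge2$, the space $\cE_{<3}$ has an orthonormal basis of minimal harmonics.
\end{proposition}

\begin{proof}
We construct a harmonic whose sign is known on a grid of parallels and meridians, and we follow its nodal domains along this grid. This is a variant of Stern's checkerboard argument \cite{St,BH}.

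\medskip
\fbox{Step~1.}~\emph{The harmonic.} Let $\kappa=\sqrt{L/(L-2)}$, and define $\phi_1\in(\frac\pi6,\frac\pi4)$ by $2\kappa\cos2\phi_1=1$. Take $\eta=0$ if $\ell$ is even, and $\eta>0$ small if $\ell$ is odd. Define
\begin{equation}\label{E-f}
f=P^0+\frac{2}{\sqrt L}\,P^1\sin(\phi-\phi_1-\eta)+\frac{2}{\sqrt{L(L-2)}}\,P^2\cos2\phi .
\end{equation}
By \eqref{E-norm}, the five Fourier components $e^{ik\phi}$, $|k|\le2$, of $f$ have equal norms. Since $\sum_{|k|\le2}e^{2\pi ijk/5}=0$ for $1\le j\le4$, the five functions $f(\theta,\phi+\frac{2\pi j}5)$, $0\le j\le 4$, form an orthogonal basis of $\cE_{<3}$. It remains to prove that $\nu(f)\le\nu_\ell$.

Using \eqref{E-rec0} with $k=1$, we write
\begin{equation}\label{E-aw}
f=a(\phi)\,P(\cos\theta)+w(\theta,\phi)\,P'(\cos\theta),
\end{equation}
where $a=1-2\kappa\cos2\phi$, and
\[
w=\frac2{\sqrt L}\sin(\phi-\phi_1-\eta)\sin\theta+\frac{4\kappa}L\cos2\phi\,\cos\theta .
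\]

\fbox{Step~2.}~\emph{The grid.} Let $\theta_1<\dots<\theta_{\ell-1}$ be the zeros of $P'(\cos\theta)$ in $(0,\pi)$, and set $\theta_0=0$, $\theta_\ell=\pi$. The number $P(\cos\theta_i)$ has sign $(-1)^i$, and so does $P'(\cos\theta)$ for $\theta_i<\theta<\theta_{i+1}$. The function $a$ has simple zeros at
\[
\phi=\phi_1,\quad\pi-\phi_1,\quad\pi+\phi_1,\quad2\pi-\phi_1 .
\]
Call $M_1,\dots,M_4$ the corresponding meridians. Let $\Gamma$ be the union of these meridians, poles included, and of the parallels $\theta=\theta_i$.

Every nodal domain of $f$ meets $\Gamma$. Indeed, the first Dirichlet eigenvalue of a nodal domain is $L$. On the other hand, a component of $\Ss^2\setminus\Gamma$ has angular width less than $\pi$. It is thus a proper subsector of a nodal domain of some $P^1\sin(\phi-\phi_0)$, and its first Dirichlet eigenvalue is larger than $L$.

For $1\le i\le\ell-1$, the meridians cut the parallel $\theta=\theta_i$ into four open arcs: $A_i$ from $M_1$ to $M_2$, $B_i$ from $M_2$ to $M_3$, $C_i$ from $M_3$ to $M_4$, and $D_i$ from $M_4$ to $M_1$. By \eqref{E-aw}, $f$ has sign $(-1)^i$ on $A_i$ and $C_i$, and sign $(-1)^{i+1}$ on $B_i$ and $D_i$. On the meridian $M_j$, we have
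\[
f=w\,P'(\cos\theta),\qquad w=\frac2L\big(\cos\theta+\sqrt L\,s_j\sin\theta\big),
\]
with $s_3=-s_1=\sin\eta$ and $s_2=-s_4=\sin(2\phi_1+\eta)$. Thus $w$ vanishes once on each $M_j$. Let $h=\lfloor\ell/2\rfloor$, so that $\theta_h=\frac\pi2$ for even $\ell$, and $\theta_h<\frac\pi2<\theta_{h+1}$ for odd $\ell$. Using \eqref{E-zero} and $\sin2\phi_1>\sqrt3/2$, we find, for $\eta$ small enough,
\begin{equation}\label{E-w}
\left\{
\begin{array}{ll}
w>0 \text{ on } M_1 \text{ and } M_3, & \text{for } 0\le\theta<\theta_h,\\[3pt]
w>0 \text{ on } M_2, & \text{for } 0\le\theta\le\theta_{\ell-1},\\[3pt]
w<0 \text{ on } M_4, & \text{for } \theta_1\le\theta\le\pi .
\end{array}
\right.
\end{equation}

At a vertex $M_j\cap\{\theta=\theta_i\}$, $1\le i\le\ell-1$, we have $f=0$ and $\partial_\phi f=a'P\ne0$. Near such a point, the sets $\{f>0\}$ and $\{f<0\}$ are connected. Hence a meridian arc which ends at the vertex, and on which $f\neq0$, lies in the same nodal domain as the adjacent parallel arc of the same sign. Since $w$ vanishes only once on each $M_j$, it follows that \emph{every nodal domain contains a pole or one of the arcs $A_i,B_i,C_i,D_i$.}

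\medskip
\fbox{Step~3.}~\emph{There are at most four nodal domains.} Let $A_0=C_0$ be the north pole, where $f=1$, and let $A_\ell=C_\ell$ be the south pole. Let $D_0$ be a short open arc of $M_4$ just north of $\theta=\theta_1$. By \eqref{E-w}, $f<0$ on $D_0$. Write $X\sim Y$ when $X$ and $Y$ lie in the same nodal domain. Following the meridian arcs $\theta_i<\theta<\theta_{i+1}$, and using \eqref{E-w}, we obtain
\[
\begin{array}{lll}
D_{i+1}\sim A_i\sim B_{i+1}\sim C_i, & 0\le i\le h-1, & \text{along } M_1,M_2,M_3,\\[3pt]
C_{i+1}\sim D_i, & 0\le i\le\ell-1, & \text{along } M_4.
\end{array}
\]
In particular, $D_{i+1}\sim D_{i-1}$ for $1\le i\le h-1$. Consequently, the two nodal domains which contain $D_0$ and $D_1$ contain all the sets
\begin{equation}\label{E-north}
A_i\ (i\le h-1),\qquad B_i,\ D_i\ (i\le h),\qquad C_i\ (i\le h+1).
\end{equation}
These two domains have opposite signs. We call them \emph{northern}, and their antipodal images \emph{southern}. The antipodal map exchanges $A_i$ with $C_{\ell-i}$, and $B_i$ with $D_{\ell-i}$. The southern domains therefore contain
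\begin{equation}\label{E-south}
A_i\ (i\ge\ell-h-1),\qquad B_i,\ D_i\ (i\ge\ell-h),\qquad C_i\ (i\ge\ell-h+1).
\end{equation}
The lists \eqref{E-north} and \eqref{E-south} include both poles and all the parallel arcs. By Step~2, every nodal domain is northern or southern.

\medskip
\fbox{Step~4.}~\emph{Crossing the equator.}

\textbf{Case $\ell=2h$.} The arc $B_h$ belongs to both lists. One northern domain is therefore also southern, and $\nu(f)\le3$.

\textbf{Case $\ell=2h+1$.} On the equator,
\[
f=\frac2{\sqrt L}\,P'(0)\sin(\phi-\phi_1-\eta).
\]
Since $\eta>0$, the half circle $\phi_1+\eta<\phi<\pi+\phi_1+\eta$, on which $f\ne0$, meets both $M_2$ and $M_3$. On these two meridians, $w>0$ for $\theta_h\le\theta\le\frac\pi2$. The half circle thus lies in the same nodal domain as $A_h$, which is southern, and as $C_h$, which is northern. The northern and southern domains of sign $(-1)^h$ coincide. Applying the antipodal map, so do the other two, and $\nu(f)=2$.
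\end{proof}

\section{Harmonics of higher order}\label{S-high}

\begin{proposition}\label{P-high}
Let $3\le m\le\ell$, and $f\in\cE_m\setminus\{0\}$. There exist arbitrarily small $v\in\cE_{<m}$ such that $f+v$ is minimal.
\end{proposition}

\begin{proof}
After scaling and rotating about the $z$-axis, we may assume that $f=Q_m(\theta)\sin m\phi$. Let $\mathcal C$ be the great circle $\{y=0\}$, parametrized by $(\sin\theta,0,\cos\theta)$ with $\theta\in\R/2\pi\mathbb Z$, and let $\Ss^2_+=\{y>0\}$. We perturb $f$ twice. The first perturbation is odd in $y$, and leaves nodal crossings only on $\mathcal C$. The second one opens these crossings.

Set $n=\ell-m$, and
\[
\omega(s)=\prod_{j=1}^{m-1}\Big(1-\frac sj\Big)=\sum_{j=0}^{m-1}a_js^j .
\]
Note that $a_0=1$, $a_1<0$ and $a_{m-1}\ne0$. For $\varepsilon>0$, define
\begin{equation}\label{E-feps}
\left\{
\begin{array}{l}
f_\varepsilon=\displaystyle\sum_{j=0}^{m-1}\frac m{m-j}\,a_j\,\varepsilon^j\,Q_{m-j}(\theta)\sin\big((m-j)\phi\big),\\[14pt]
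H_\varepsilon(t)=\displaystyle\sum_{j=0}^{m-1}a_j\,\varepsilon^j\,p_{m-j}(t).
\end{array}
\right.
\end{equation}
Then $f_\varepsilon-f$ belongs to $\cE_{<m}$ and tends to $0$ with $\varepsilon$. The polynomial $H_\varepsilon$ has degree $\ell-1$. Since $\sin^k\theta\sin k\phi=\operatorname{Im}(x+iy)^k$, the function $f_\varepsilon/y$ is a polynomial, even in $y$. By \eqref{E-Q}, its restriction to $\mathcal C$ is $m\,h(\theta)$, where
\[
h(\theta)=\sin^{\ell-1}\theta\;H_\varepsilon(\cot\theta).
\]

\fbox{Step~1.}~\emph{For small $\varepsilon$, the function $f_\varepsilon$ has at most $\ell$ nodal domains in $\Ss^2_+$.}

Let $\vartheta_1<\dots<\vartheta_n$ be the zeros of $Q_m$ in $(0,\pi)$, and set $\vartheta_0=0$, $\vartheta_{n+1}=\pi$. The nodal domains of $f$ in $\Ss^2_+$ are the boxes
\[
U_{i,j}=(\vartheta_i,\vartheta_{i+1})\times\Big(\frac{j\pi}m,\frac{(j+1)\pi}m\Big),\qquad 0\le i\le n,\quad 0\le j\le m-1,
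\]
and $f$ has sign $(-1)^{i+j}$ on $U_{i,j}$. Consider a crossing $(\vartheta_i,j\pi/m)$, with $1\le i\le n$ and $1\le j\le m-1$. By interlacing, $Q_{m-1}(\vartheta_i)$ has sign $(-1)^i$. Moreover, $\sin((m-1)j\pi/m)$ has sign $(-1)^{j+1}$, and $a_1<0$. The first order term of $f_\varepsilon$ therefore has sign $(-1)^{i+j}$ at this crossing, and it links $U_{i-1,j-1}$ and $U_{i,j}$. The difference $i-j$ takes $n+m=\ell$ values. The assertion follows from Lemmas~\ref{L-core} and \ref{L-link}.

\medskip
\fbox{Step~2.}~\emph{For small $\varepsilon$, the polynomial $H_\varepsilon$ has $\ell-1$ simple real zeros. At each of them, $\widetilde H_\varepsilon:=\partial_\varepsilon H_\varepsilon$ has the same sign as $H_\varepsilon'$.}

As $\varepsilon\to0$, the polynomial $H_\varepsilon$ tends to $p_m$. It thus has a simple real zero near each of the $n$ zeros $t_i$ of $p_m$. At this zero,
\[
\widetilde H_\varepsilon/H'_\varepsilon\longrightarrow a_1\,p_{m-1}(t_i)/p_m'(t_i).
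\]
The limit is positive, because interlacing gives $p_{m-1}(t_i)/p'_m(t_i)<0$. To find the other zeros, we use the limits of polynomials in $s$,
\[
\varepsilon^nH_\varepsilon(s/\varepsilon)\to s^n\omega(s),\qquad
\varepsilon^{n+1}\widetilde H_\varepsilon(s/\varepsilon)\to s^{n+1}\omega'(s).
\]
For $1\le j\le m-1$, they provide a simple real zero $(j+o(1))/\varepsilon$, at which $\varepsilon^2\widetilde H_\varepsilon/H'_\varepsilon\to j>0$. This accounts for $n+m-1=\ell-1$ zeros, and proves the assertion.

We now fix a small $\varepsilon$, and set $\tilde h(\theta)=\sin^{\ell-1}\theta\,\widetilde H_\varepsilon(\cot\theta)$. The function $h$ has exactly $2\ell-2$ zeros on $\mathcal C$, all simple, and none at a pole. At each of them, $\tilde h$ has the sign of $-h'$. Hence \emph{the sign of $\tilde h$ alternates along the zeros of $h$.}

\medskip
\fbox{Step~3.}~\emph{The nodal set of $f_\varepsilon$ in $\Ss^2_+$ consists of $\ell-1$ disjoint regular arcs, which join the zeros of $h$ in pairs.}

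The closure of this set is a finite graph. Exactly one edge reaches each zero of $h$, transversally to $\mathcal C$, and no other point of $\mathcal C$ is reached. The interior vertices are the critical zeros of $f_\varepsilon$, and have even degrees $d_v\ge4$, see \cite{Ch}. Let $c$ be the number of components which do not reach $\mathcal C$. By Euler's formula, the number of nodal domains in $\Ss^2_+$ is
\[
\ell+c+\sum_v\Big(\frac{d_v}2-1\Big).
\]
By Step~1, $c=0$ and there are no interior vertices. This proves the assertion.

The arcs cut $\Ss^2_+$ into $\ell$ \emph{cells}. Each cell has an open interval of $\mathcal C$ in its boundary, and the adjacency graph $\mathcal T$ of the cells is a tree. Because the arcs are disjoint, there is an even number of zeros of $h$ between the two endpoints of an arc. By Step~2, $\tilde h$ has opposite signs at these endpoints.

\medskip
\fbox{Step~4.}~\emph{There is a pair of antipodal points of $\mathcal C$, different from the poles and from the zeros of $h$, which is separated by no arc if $\ell$ is odd, and by exactly one arc if $\ell$ is even.}

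The rotation $\varrho(x,y,z)=(-x,y,-z)$ preserves $\Ss^2_+$, fixes its centre $o$, and acts antipodally on $\mathcal C$. Moreover, $f_\varepsilon\circ\varrho=(-1)^{\ell+1}f_\varepsilon$.

If $\ell$ is odd, $o$ is a critical point of $f_\varepsilon$. By Step~3, it lies in a cell $U$, and $\varrho(U)=U$. If $\ell$ is even, $o$ lies on an arc, and $\varrho$ exchanges the two cells adjacent to this arc. In that case, let $U$ be one of them. In both cases, it suffices to take a suitable point in an interval of $\partial U\cap\mathcal C$, and its image under $\varrho$. We call $\theta_*$ and $\theta_*+\pi$ the parameters of these points, and $t_*=\cot\theta_*$.

\medskip
\fbox{Step~5.}~\emph{Opening the crossings on $\mathcal C$.}

The polynomial $\widetilde H_\varepsilon$ is a linear combination of $p_1,\dots,p_{m-1}$. By \eqref{E-rec}, $(t-t_*)\widetilde H_\varepsilon$ is a linear combination of $p_0,\dots,p_m$. We remove the term $p_m$ by subtracting a multiple of $H_\varepsilon$,
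\[
(t-t_*)\widetilde H_\varepsilon-\gamma H_\varepsilon=\sum_{k=0}^{m-1}\gamma_k\,p_k ,
\]
and we define
\[
g=\sum_{k=0}^{m-1}\gamma_k\,Q_k(\theta)\cos k\phi\ \in\ \cE_{<m}.
\]
By \eqref{E-Q}, at the zeros of $h$ on $\mathcal C$ we have
\[
g=(\cos\theta-t_*\sin\theta)\,\tilde h(\theta)\ne0 .
\]
The first factor changes sign only at $\theta_*$ and $\theta_*+\pi$. By Steps~3 and 4, $g$ has opposite signs at the two endpoints of every arc, with exactly one exception when $\ell$ is even.

The nodal domains of $f_\varepsilon$ are the cells and their mirror images in $\mathcal C$. Among a cell $U$ and its mirror image, call $U^+$ the one on which $f_\varepsilon>0$, and $U^-$ the other. Let $U,U'$ be the cells adjacent to a given arc. At each endpoint of the arc, two nodal lines of $f_\varepsilon$ cross. One pair of opposite sectors belongs to $U^+$ and $U'^+$, the other to $U^-$ and $U'^-$. If $g$ has opposite signs at the endpoints, it links both pairs. For the exceptional arc, it links one pair.

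Thus $g$ links the nodal domains of $f_\varepsilon$ along two copies of the tree $\mathcal T$, from which one edge in all has been removed when $\ell$ is even. By Lemmas~\ref{L-core} and \ref{L-link}, $\nu(f_\varepsilon+\delta g)\le\nu_\ell$ for small $\delta>0$. We take $v=f_\varepsilon-f+\delta g$.
\end{proof}

\section{Eigenbases on $\Ss^2$ and $\RP^2$}\label{S-bas}

\begin{theorem}\label{T-basis}
For every $\ell\ge1$, the space $\cH_\ell$ has an orthonormal basis whose elements all have exactly two nodal domains if $\ell$ is odd, and exactly three if $\ell$ is even. As a consequence,
\begin{enumerate}
\item the round sphere has an eigenbasis with $\nu(u_k)\le3$ for all $k$;
\item the round projective plane has an eigenbasis with $\nu(u_k)=2$ for all $k\ge2$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\ell=1$, any orthonormal basis will do. For $\ell\ge2$, let $e_1,\dots,e_5$ be the basis of $\cE_{<3}$ given by Proposition~\ref{P-low}. Complete it with orthonormal bases of $\cE_3,\dots,\cE_\ell$, in this order, to get $e_1,\dots,e_{2\ell+1}$. We show by induction on $i\ge5$ that $F_i=\operatorname{span}\{e_1,\dots,e_i\}$ has an orthonormal basis of minimal harmonics.

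Let $f_1,\dots,f_i$ be such a basis, and let $m$ be the order of $e_{i+1}$, so that $\cE_{<m}\subset F_i$. By Proposition~\ref{P-high}, there are arbitrarily small $v\in F_i$ such that $e_{i+1}+v$ is minimal. Let $R$ be the rotation of $F_{i+1}$, in the plane spanned by $e_{i+1}$ and $v$, which sends $e_{i+1}$ to $(e_{i+1}+v)/\|e_{i+1}+v\|$. It tends to the identity as $v\to0$. Minimality is an open condition, by Lemma~\ref{L-core}. For $v$ small enough, $Rf_1,\dots,Rf_i,Re_{i+1}$ is therefore an orthonormal basis of $F_{i+1}$ made of minimal harmonics.

Assertion~(1) follows. The eigenfunctions of $\RP^2$ are the harmonics of even degree, so that Assertion~(2) follows from Lemma~\ref{L-even}.
\end{proof}

\begin{remark}
Theorem~\ref{T-basis} answers Question~\ref{Q}(1) negatively. By Theorem~\ref{T-SL}, it is optimal in every degree.
\end{remark}

\section{Metrics with prescribed eigenfunctions}\label{S-met}

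\subsection{Results and method}

\begin{theorem}\label{T-met}
Let $n\ge2$. There exist real analytic metrics on $\Ss^2$, conformal to $g_0$ and arbitrarily close to it in the $C^\infty$ topology, such that $\lambda_1,\dots,\lambda_n$ are simple and $\nu(u_k)\le3$ for $k\le n$. The same statement holds on $\RP^2$, with $\nu(u_k)=2$ for $2\le k\le n$.
\end{theorem}

This answers Question~\ref{Q}(2) negatively, even among metrics with almost constant curvature. We deduce it from Theorem~\ref{T-basis} and the following proposition.

\begin{proposition}\label{P-met}
Let $N\ge1$, and choose an orthonormal basis of $\cH_\ell$ for each $1\le\ell\le N$. There exists an even polynomial $V$ on $\Ss^2$ with the following properties.
\begin{enumerate}
\item For small $\varepsilon>0$, the first $(N+1)^2$ eigenvalues of the metric $(1+\varepsilon V)g_0$ are simple.
\item As $\varepsilon\to0$, the corresponding nonconstant eigenfunctions, suitably normalized and ordered, converge uniformly to the elements of the chosen bases.
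\end{enumerate}
\end{proposition}

First order perturbation theory is not sufficient for this purpose. At that order, only the $O(N^2)$ components of $V$ of degree at most $2N$ play a role, whereas the bases depend on a number of parameters of order $N^3$. We shall instead take $V$ of high degree, so that the first order vanishes, and prescribe the second order term. The argument is in the spirit of the second order open mapping theorems of control theory \cite[Chapter~20]{AS}, although we do not use them.

\subsection{The second order term}

Let $\mu_\ell=\ell(\ell+1)$, let $\Pi_\ell$ be the orthogonal projection onto $\cH_\ell$, and let
\[
R_\ell=\sum_{j\ne\ell}(\mu_j-\mu_\ell)^{-1}\Pi_j .
\]
Call $\cV_J$ the space of finite sums of spherical harmonics of even degrees at least $J$, and $\cV=\cV_{2N+1}$. For $V\in\cV$, define
\[
S_\ell(V)=\Pi_\ell\,V R_\ell V\,\Pi_\ell ,
\]
viewed as a symmetric operator on $\cH_\ell$. Let $\cS$ be the space of $N$-tuples of traceless symmetric operators on $\cH_1,\dots,\cH_N$, with the trace inner product. Let $q(V)\in\cS$ be the $N$-tuple of the traceless parts of the operators $S_\ell(V)$.

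The quadratic map $q$ commutes with the action of $SO(3)$. By Schur's lemma, $\cS$ has no nonzero invariant vector. We say that $V,V'\in\cV$ are \emph{separated} if every degree which occurs in $V$ differs by more than $2N$ from every degree which occurs in $V'$. Multiplication by an element of $\cH_\ell$ changes degrees by at most $\ell$. For separated $V,V'$, and $\ell\le N$, we thus have $\Pi_\ell VR_\ell V'\Pi_\ell=0$, and
\begin{equation}\label{E-add}
q(V+V')=q(V)+q(V').
\end{equation}

\begin{lemma}\label{L-nz}
For all $B\in\cS\setminus\{0\}$ and $J>2N$, there exists $V\in\cV_J$ such that $\langle B,q(V)\rangle\ne0$.
\end{lemma}

\begin{proof}
We identify operators with their integral kernels, which are functions of $(\xi,\zeta)\in\Ss^2\times\Ss^2$. Then
\[
\langle B,q(V)\rangle=\iint k(\xi,\zeta)V(\xi)V(\zeta),\qquad k=\sum_{\ell=1}^NB_\ell(\xi,\zeta)\,R_\ell(\xi,\zeta).
\]
We first note that
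\begin{equation}\label{E-log}
R_\ell(\xi,\zeta)=-\frac1{4\pi}P_\ell(\xi\cdot\zeta)\log(1-\xi\cdot\zeta)+\text{a polynomial in }\xi\cdot\zeta .
\end{equation}
Indeed, the Legendre operator $\frac d{dt}(1-t^2)\frac d{dt}+\mu_\ell$ maps $P_\ell(t)\log(1-t)$ to the polynomial $-2(1+t)P_\ell'-P_\ell$. Hence $-\Delta-\mu_\ell$ maps the first term of \eqref{E-log} to the Dirac mass plus a polynomial. The same is true of $R_\ell$, so that the difference has finitely many harmonic components.

Assume that $\langle B,q\rangle$ vanishes on $\cV_J$. By polarization, the component of $k$ in $\cH_j\otimes\cH_{j'}$ vanishes for all even $j,j'\ge J$. It also vanishes when $|j-j'|>2N$, for the same reason as in \eqref{E-add}. Since $k(-\xi,-\zeta)=k(\xi,\zeta)$, the function $k(\xi,\zeta)+k(\xi,-\zeta)$ is even in each variable. It therefore has finitely many components, and is a polynomial. Its second term is analytic near the diagonal. By \eqref{E-log}, so is
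\[
p(\xi,\zeta)\log(1-\xi\cdot\zeta),\qquad\text{where}\quad p=\sum_{\ell=1}^NB_\ell(\xi,\zeta)P_\ell(\xi\cdot\zeta).
\]
The function $\log(1-\cos s)$ is not meromorphic at $s=0$. Restricting $\zeta$ to the great circles through $\xi$, we conclude that $p=0$.

Let $\ell$ be the largest index such that $B_\ell\ne0$. Inserting powers of $\xi\cdot\xi$ and $\zeta\cdot\zeta$, write $p$ as a polynomial which is homogeneous of degree $2\ell$ in each of $\xi,\zeta\in\R^3$. This polynomial vanishes identically. Restrict it to $\mathcal Q\times\mathcal Q$, where $\mathcal Q$ is the complex cone $\{\xi\in\mathbb C^3:\xi\cdot\xi=0\}$. Only the leading term remains, and we get
\[
B_\ell(\xi,\zeta)\,(\xi\cdot\zeta)^\ell=0\quad\text{on }\mathcal Q\times\mathcal Q .
\]
As $\mathcal Q\times\mathcal Q$ is irreducible, $B_\ell$ vanishes on it. A homogeneous harmonic polynomial which vanishes on $\mathcal Q$ is divisible by $\xi\cdot\xi$, and hence is zero. Applying this in each variable gives $B_\ell=0$, a contradiction.
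\end{proof}

\begin{lemma}\label{L-onto}
The map $q:\cV\to\cS$ is surjective.
\end{lemma}

\begin{proof}
A finite family \emph{positively spans} a space $W$ if every vector of $W$ is a combination of its members with nonnegative coefficients. Equivalently, every nonzero linear form on $W$ is positive on some member. This is an open condition on the family.

\smallskip
\textbf{Claim.} Let $W\subset\cS$ be an $SO(3)$-invariant subspace, with orthogonal projection $\pi_W$. There exist pairwise separated $V_1,\dots,V_r\in\cV$ such that the vectors $\pi_Wq(V_i)$ positively span $W$.

\smallskip
We use induction on $\dim W$, the case $W=\{0\}$ being trivial. By Lemma~\ref{L-nz}, for each $J>2N$ there is $V^{(J)}\in\cV_J$ with $\|\pi_Wq(V^{(J)})\|=1$. Along a subsequence, $\pi_Wq(V^{(J)})$ converges to a unit vector $w$. Let $W_1$ be the span of the orbit of $w$.

The Haar average of this orbit is invariant, and hence zero. Every nonzero linear form on $W_1$ therefore takes a positive value on the orbit. By compactness, there are rotations $\varrho_1,\dots,\varrho_s$ such that the vectors $\varrho_aw$ positively span $W_1$. Apply the induction hypothesis to the orthogonal complement of $W_1$ in $W$, to get $V_1,\dots,V_{r'}$. The vectors $\pi_Wq(V_i)$ and $\varrho_aw$ together positively span $W$. This remains true if each $\varrho_aw$ is replaced by
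\[
\pi_Wq(\varrho_aV^{(J_a)})=\varrho_a\,\pi_Wq(V^{(J_a)}),
\]
with $J_a$ large in the subsequence. Choosing $J_1,\dots,J_s$ successively, we can also make all the functions pairwise separated. This proves the claim.

Take $W=\cS$. By \eqref{E-add}, $q(\sum t_iV_i)=\sum t_i^2\,q(V_i)$, and every element of $\cS$ has this form.
\end{proof}

\subsection{Proofs of Proposition~\ref{P-met} and Theorem~\ref{T-met}}

\begin{proof}[Proof of Proposition~\ref{P-met}]
By Lemma~\ref{L-onto}, there is $V\in\cV$ such that each $S_\ell(V)$, $1\le\ell\le N$, has simple eigenvalues, with the chosen basis of $\cH_\ell$ as eigenvectors. The eigenvalue equation of the metric $(1+\varepsilon V)g_0$ reads
\[
-\Delta_{g_0}u=\mu\,(1+\varepsilon V)\,u .
\]
By Rellich's theorem \cite[Chapter~VII]{Ka}, the eigenpairs near $\mu_\ell$ form $2\ell+1$ analytic branches
\[
\mu=\mu_\ell+\varepsilon\mu'+\varepsilon^2\mu''+\cdots,\qquad u=\psi_0+\varepsilon\psi_1+\varepsilon^2\psi_2+\cdots,
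\]
whose initial values $\psi_0$ form an orthonormal basis of $\cH_\ell$. The terms of order $\varepsilon$ give
\[
(-\Delta_{g_0}-\mu_\ell)\psi_1=\mu'\psi_0+\mu_\ell V\psi_0 .
\]
All degrees in $V$ exceed $2N$, so that $\Pi_\ell V\Pi_\ell=0$. Hence $\mu'=0$, and $\psi_1-\mu_\ell R_\ell V\psi_0\in\cH_\ell$. The terms of order $\varepsilon^2$ give
\[
(-\Delta_{g_0}-\mu_\ell)\psi_2=\mu''\psi_0+\mu_\ell V\psi_1 .
\]
Applying $\Pi_\ell$, we obtain $\mu''\psi_0=-\mu_\ell^2\,S_\ell(V)\psi_0$. The functions $\psi_0$ are therefore the chosen basis vectors, up to order and sign, and the numbers $\mu''$ are pairwise distinct. This proves Assertion~(1). Assertion~(2) follows by elliptic regularity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-met}]
Apply Proposition~\ref{P-met} with $N=2n$ to the bases of Theorem~\ref{T-basis}. For small $\varepsilon$, Lemma~\ref{L-core} applies with $\rho=\mu(1+\varepsilon V)$. Each eigenfunction issued from $\cH_\ell$, $1\le\ell\le N$, thus has at most $\nu_\ell\le3$ nodal domains. This proves the assertion on $\Ss^2$.

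Since $V$ is even, the metric descends to $\RP^2$. The eigenvalues under consideration are simple, so that each eigenfunction is even or odd, with the same parity as its limit. The first eigenfunctions of $\RP^2$ are those issued from even degrees, and we conclude with Lemma~\ref{L-even}.
\end{proof}

\section{Final comments}\label{S-fin}

Theorem~\ref{T-basis} is not a consequence of unbounded multiplicities alone. On the square torus $\R^2/2\pi\mathbb Z^2$, the multiplicities are unbounded, but the eigenfunctions with eigenvalue $m^2$, $m=3^j$, are the functions $\alpha\cos(mx-\alpha')+\beta\cos(my-\beta')$. Each of them has at least $2m$ nodal domains. The nodal count is thus unbounded along every eigenbasis of this torus.

We do not know whether there is a smooth closed surface on which \emph{all} eigenfunctions have a bounded number of nodal domains. The round sphere is not an example, because of the zonal harmonics. In Theorem~\ref{T-met}, the metric depends on $n$, and our argument gives no control beyond the first $N$ clusters. The theorem does show that, if every metric on $\Ss^2$ has an eigenfunction with at least four nodal domains, then the least label of such an eigenfunction is unbounded in every $C^\infty$ neighbourhood of the round metric.

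\begin{thebibliography}{99}

\bibitem{AS} A.~Agrachev and Yu.~Sachkov. \emph{Control Theory from the Geometric Viewpoint}. Springer, 2004.

\bibitem{BH} P.~B\'erard and B.~Helffer. A.~Stern's analysis of the nodal sets of some families of spherical harmonics revisited. \emph{Monatsh. Math.} 180 (2016).

\bibitem{BHH} V.~Bonnaillie-No\"el, B.~Helffer and T.~Hoffmann-Ostenhof. Nodal domains, spectral minimal partitions, and their relation to Aharonov--Bohm operators. arXiv:1711.01174.

\bibitem{Ch} S.-Y.~Cheng. Eigenfunctions and nodal sets. \emph{Comment. Math. Helv.} 51 (1976).

\bibitem{GRS} A.~Ghosh, A.~Reznikov and P.~Sarnak. Nodal domains of Maass forms I. \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem{JZ1} J.~Jung and S.~Zelditch. Number of nodal domains and singular points of eigenfunctions of negatively curved surfaces with an isometric involution. \emph{J. Differential Geom.} 102 (2016).

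\bibitem{JZ2} J.~Jung and S.~Zelditch. Boundedness of the number of nodal domains for eigenfunctions of generic Kaluza--Klein 3-folds. \emph{Ann. Inst. Fourier} 70 (2020).

\bibitem{Ka} T.~Kato. \emph{Perturbation Theory for Linear Operators}. Second edition, Springer, 1976.

\bibitem{Le} H.~Lewy. On the minimum number of domains in which the nodal lines of spherical harmonics divide the sphere. \emph{Comm. Partial Differential Equations} 2 (1977).

\bibitem{NS} F.~Nazarov and M.~Sodin. On the number of nodal domains of random spherical harmonics. \emph{Amer. J. Math.} 131 (2009).

\bibitem{St} A.~Stern. \emph{Bemerkungen \"uber asymptotisches Verhalten von Eigenwerten und Eigenfunktionen}. Dissertation, G\"ottingen, 1925.

\bibitem{Ze} S.~Zelditch. Local and global analysis of nodal sets. arXiv:1808.03342.

\end{thebibliography}

\end{document}
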